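\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fst}{\mathfrak{g}_1}
\newcommand{\snd}{\mathfrak{g}_2}
\newcommand{\vecU}{\mathbf{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\clk}{\mathsf{p}}
\newcommand{\tc}{\,:\,}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The critical dimension of a $2$-step group]{The critical dimension for stable spectral multiplier theorems on $2$-step stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to each $2$-step stratified group $G$ a rational number $D$, which lies between the topological dimension $d$ and the homogeneous dimension and can be computed from the structure constants. We prove that a Mihlin--H\"ormander condition of order $s>D/2$ suffices for the $L^p$-boundedness of spectral multipliers of any homogeneous sublaplacian on $G$, of any positive Rockland operator, and of any positive definite system obtained from a sublaplacian by adding lower-order terms with constant operator coefficients. For the last class, the order $D/2$ is sharp on every $2$-step group. Hence the multiplier theorem of Euclidean type holds in this stable form if and only if $D=d$. This is the case, for instance, when the commutator forms of $G$ have constant rank.
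\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $G$ is a $2$-step stratified group, with Lie algebra $\mathfrak g=\fst\oplus\snd$, where $\snd=[\fst,\fst]\neq\{0\}$ is central. If $d_j=\dim\mathfrak g_j$, then $d=d_1+d_2$ and $Q=d_1+2d_2$ are its topological and homogeneous dimensions. An inner product on $\fst$, with orthonormal basis $\{X_j\}_j$, gives the homogeneous sublaplacian $L=\sum_jP_j^2$, where $P_j=-iX_j$. We measure the smoothness of a bounded Borel function $F:\R\to\C$ by
\[
\|F\|_{q,s}=\sup_{t>0}\|F(t\cdot)\,\chi\|_{W_q^s},
\]
where $W_q^s$ is the $L^q$ Sobolev space and $\chi\not\equiv0$ is smooth and supported in $[1/2,2]$. The basic result on spectral multipliers of $L$ is the following.

\begin{thm}[Christ \cite{Christ}, Mauceri and Meda \cite{MauceriMeda}]\label{thm:cmm}
If $\|F\|_{2,s}<\infty$ for some $s>Q/2$, then $F(L)$ has weak type $(1,1)$ and is $L^p$-bounded for $1<p<\infty$.
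\end{thm}

Write $\varsigma(L)$ for the least number that can replace $Q/2$ here. M\"uller and Stein \cite{MuellerStein} and Hebisch \cite{Hebisch} discovered that $\varsigma(L)=d/2$ on Heisenberg and related groups, and further classes were treated in \cite{HZ,MartiniJoint,MartiniHR,MMN32}. Our starting point is the work \cite{MMnew} of Martini and M\"uller, who proved this equality for $d_2\le2$ and for $d\le7$, and left open whether it holds on all $2$-step groups. They later showed that $d/2\le\varsigma(L)<Q/2$ in general \cite{MMtop}; the lower bound extends to all sublaplacians on manifolds \cite{MMNG}.

Yang \cite{Yang} has recently answered the question in the negative.\footnote{A preprint of Mao and Zhang on this subject is mentioned in \cite{MMwave}; we have not seen it.} He expresses $\varsigma(L)$ as the growth rate of the $L^1$-norms of certain averaged wave kernels, and evaluates it for a family of sublaplacians on one particular group. There $\varsigma(L)$ exceeds $d/2$, is nowhere continuous as a function of the coefficients of $L$, and depends on their Diophantine properties. So the group alone does not determine $\varsigma(L)$, and one is left without a candidate for the dimension that should replace $Q$ in Theorem~\ref{thm:cmm}.

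We show that there is such a dimension, and that it is an algebraic invariant of $G$, once the multiplier theorem is required to be stable under lower-order perturbations. By these we mean the left-invariant systems
\begin{equation}\label{eq:system}
H=L+\sum_{j=1}^{d_1}B_jP_j+B_0\qquad\text{on }L^2(G;\HH),
\end{equation}
where $B_0,\dots,B_{d_1}$ are bounded self-adjoint operators on a separable Hilbert space $\HH$. Equivalently, $H$ is the sublaplacian of an invariant unitary connection plus a constant potential.

The dimension is defined as follows. For $\eta\in\snd^*$, let $J_\eta$ be given by $\langle J_\eta x,x'\rangle=\eta([x,x'])$ for $x,x'\in\fst$, and set $S_\eta=(1-J_\eta^2)^{1/2}$. Let $\{e_j\}_j$ be an orthonormal basis of eigenvectors of $S_\eta$, with eigenvalues $1\le\beta_1\le\dots\le\beta_{d_1}$, and consider the convex body
\[
\CC_\eta=\Bigl\{\sum_jx_je_j+\sum_{j,k}w_{jk}[e_j,e_k]\tc\sum_j\beta_j^2x_j^2\le1,\ \sum_{j,k}(\beta_j^2+\beta_k^2)w_{jk}^2\le1\Bigr\}
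\]
in $\mathfrak g\cong G$. It should be thought of as the unit ball of the subgroup generated by the approximate kernel of $J_\eta$. With $|\cdot|$ denoting Lebesgue measure, set
\begin{equation}\label{eq:D}
\rho_R=\int_{|\eta|\le R}\frac{\ind_{\CC_\eta}}{|\CC_\eta|}\,d\eta,\qquad I(R)=\int_G\rho_R^{1/2},\qquad D=d+2\lim_{R\to\infty}\frac{\log I(R)}{\log R}.
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be any $2$-step stratified group.
\begin{itemize}
\item[(i)] Let $H$ be a homogeneous sublaplacian, or any positive Rockland operator, on $G$. If $\|F\|_{2,s}<\infty$ for some $s>D/2$, then $F(H)$ has weak type $(1,1)$ and is bounded on $L^p(G)$ for $1<p<\infty$.
\item[(ii)] Let $H$ be a system \eqref{eq:system} with spectrum in $(0,\infty)$. If $\|F\|_{\infty,s}<\infty$ for some $s>D/2$, then $F(H)$ has weak type $(1,1)$ and is bounded on $L^p(G;\HH)$ for $1<p<\infty$.
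\item[(iii)] The order $D/2$ in (ii) is sharp. For every $L$ there is a system $H$ as in (ii) such that, for each $s<D/2$, some $F\in W_\infty^s$ with compact support in $(0,\infty)$ gives an operator $F(H)$ that is unbounded on $L^p(G;\HH)$ for some $p\in(1,2)$.
\end{itemize}
\end{thm}

The next theorem lists some properties of $D$. In it, $r$ is the least rank of $J_\eta$ for $\eta\ne0$, so that $r\ge2$.

\begin{thm}\label{thm:D}
\begin{itemize}
\item[(i)] The limit in \eqref{eq:D} exists, and $D$ is a rational number depending only on the Lie algebra $\mathfrak g$. It takes finitely many values for each $d$, and an algorithm computes it from the structure constants when these are algebraic numbers.
\item[(ii)] $D$ is additive under direct products, a factor $\R^n$ contributing $n$.
\item[(iii)] If the rank of $J_\eta$ is the same for all $\eta\neq0$, then $D=d$.
\item[(iv)] $d\le D\le d+\max\{0,d_2-r-1\}$.
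\item[(v)] $D\le d+\max_{k\in\N}2k(d_1-1-2k)$, with equality for the free $2$-step groups.
\end{itemize}
\end{thm}

Thus the multiplier theorem of Euclidean type holds for all the systems in Theorem~\ref{thm:main}(ii) exactly when $D=d$, and in that case $\varsigma(L)=d/2$ for every homogeneous sublaplacian. By Theorem~\ref{thm:D}(ii)--(iv), this covers the M\'etivier groups, the groups of \cite{MartiniHR,MMN32,MMnew}, and their direct products. No information on the eigenvalues of $J_\eta$ or on their singularities is needed.

We stress that, when $D>d$, we do not determine $\varsigma(L)$ for an individual scalar sublaplacian. We obtain only $\varsigma(L)\le D/2$, and Yang's example shows that the inequality can be strict. The space $\HH$ in Theorem~\ref{thm:main}(iii) is infinite-dimensional. For matrix systems, $D/2$ is the sharp order for bounds that are uniform in the size of the matrices.

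Theorem~\ref{thm:main} will be deduced from two statements on compactly supported multipliers. Let $|g|_G$ be the Carnot--Carath\'eodory distance of $g$ from the identity.

\begin{prp}\label{prp:upper}
Let $H$ be a positive Rockland operator and $q=2$, or a system \eqref{eq:system} and $q=\infty$. If $\phi$ is a Schwartz function, $F$ is supported in $[1/2,2]$, $\alpha\ge0$ and $s>\alpha+D/2$, then
\[
\|(1+|\cdot|_G)^\alpha F(H)\phi\|_1\le C\|F\|_{W_q^s}.
\]
For systems, $C$ is uniform in $\HH$, in bounded $B_j$, and in $\phi$ with bounded Schwartz seminorms.
\end{prp}

\begin{prp}\label{prp:lower}
For every $\epsilon>0$ and all large $T$, there are a system $H_T$ of the form \eqref{eq:system}, whose coefficients $B_j$ tend to $0$ in norm as $T\to\infty$, and a time $t_0\in[0,T]$, such that
\[
\|e^{-it_0H_T}\chi(H_T)\|_{p\to p}\ge c_\epsilon\,T^{D/2-Q(1-1/p)-\epsilon}\qquad\text{for }1\le p\le2.
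\]
\end{prp}

As in \cite{MMnew}, we cut the kernel along the spectrum of the central derivatives, and apply the Cauchy--Schwarz inequality to each piece separately. We do not differentiate a formula for the kernel, however. A commutator argument shows that, up to time $T$, the part of a wave with central frequency $(\eta+O(1))/T$ stays in the dilate $\delta_T\CC_\eta$. It remains to understand how the bodies $\CC_\eta$ overlap. This is a problem of Kakeya type, which can be solved because the family is semialgebraic; here we borrow an argument of Katz and Rogers \cite{KR}.

For the converse, we drive the Schr\"odinger equation by a weak force, consisting of finitely many nonresonant pulses with random amplitudes. Its net effect is a random phase depending on the central frequency, and this spreads the wave over the whole of $\delta_T\CC_\eta$, for many $\eta$ at once. The amplitudes and the time variable are then absorbed into $\HH$.

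Sections \ref{s:semialg} and \ref{s:decomp} contain the geometry. Proposition~\ref{prp:upper} is proved in \S\ref{s:upper}, and Proposition~\ref{prp:lower} in \S\ref{s:driven} and \S\ref{s:lower}. The proof of Theorem~\ref{thm:D} is completed in \S\ref{s:examples}.

\section{Convex bodies and semialgebraic sets}\label{s:semialg}

We use exponential coordinates $g=(x,u)$, so that
\[
(x,u)(x',u')=(x+x',u+u'+[x,x']/2),\qquad\delta_t(x,u)=(tx,t^2u),
\]
and we identify $\snd$ and $\snd^*$ with $\R^{d_2}$. The Euclidean norm $|g|$ and the scalar multiples $\lambda g$ refer to the vector space $\mathfrak g$.

The body $\CC_\eta$ is a product $\CC^1_\eta\times\CC^2_\eta$ of ellipsoids. The first is the unit ball of the quadratic form $S_\eta^2$. The second is the image, under the bracket, of the unit ball of the form $S_\eta^2\otimes1+1\otimes S_\eta^2$ on $\fst\otimes\fst$, and its support function is
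\begin{equation}\label{eq:dualnorm}
\|\nu\|_\eta=\Bigl(\sum_{j,k}\frac{\nu([e_j,e_k])^2}{\beta_j^2+\beta_k^2}\Bigr)^{1/2},\qquad\nu\in\snd^*.
\end{equation}
Let $N_\eta$ be the norm on $\mathfrak g$ with unit ball $\CC_\eta$. From $|S_\eta x|^2=|x|^2+|J_\eta x|^2$ we get, for $t>0$,
\begin{equation}\label{eq:slow}
N_{\eta'}\lesssim(1+|\eta-\eta'|)N_\eta,\qquad N_{t\eta}\le\max\{1,t\}N_\eta,\qquad|g|\lesssim N_\eta(g)\lesssim(1+|\eta|)|g|.
\end{equation}
In particular all the $\CC_\eta$ lie in a fixed cube $\square$. For $E\subseteq\snd^*$ we write $\CC(E)=\bigcup_{\eta\in E}\CC_\eta$.

We shall use the following standard facts \cite{BPR,vdD}. Sets defined from semialgebraic sets by first-order formulas are semialgebraic, and quantifiers can be eliminated effectively. The members of a semialgebraic family have a bounded number of connected components. Semialgebraic surjections have semialgebraic sections, and semialgebraic maps are $C^1$ off a closed null set. A positive semialgebraic function of $R$ is asymptotic to $cR^\kappa$ as $R\to\infty$, with $\kappa$ rational, and only finitely many exponents $\kappa$ occur in a semialgebraic family.

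We write $a\lessapprox b$ if $a\le C(\log R)^Cb$ for some constant $C$ and all $R\ge2$, and $a\approx b$ if this holds in both directions. Call a function $f(R,y)$, defined for $R\ge2$ and $y$ in a fixed compact box, \emph{moderate} if it is semialgebraic and $R^{-C}\le f\le R^C$ for some $C$.

\begin{lem}\label{lem:integration}
If $f(R,y,z)$ is moderate, then $\int f(R,y,z)\,dz\approx f^\flat(R,y)$ for some moderate $f^\flat$.
\end{lem}
\begin{proof}
By iteration we may assume that $z$ is one-dimensional. Let $f^\flat(R,y)$ be the supremum of $|Z|\inf_{z\in Z}f(R,y,z)$ over all subintervals $Z$ of the range of $z$. This function is moderate and does not exceed the integral. Each set $\{z\tc f\ge\tau\}$ consists of boundedly many intervals, so its measure is $\lesssim f^\flat/\tau$. We conclude by summing over the $O(\log R)$ relevant dyadic values of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
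Up to a dimensional constant, $|\CC_\eta|^2$ is a rational function of $\eta$ and of the structure constants. Hence
\[
1+R^{d_2}\,\ind_{\{|\eta|\le1\}}\,\ind_{\CC_{R\eta}}(g)/|\CC_{R\eta}|,\qquad g\in\square,\ \eta\in[-1,1]^{d_2},
\]
is moderate, and Lemma~\ref{lem:integration} gives a moderate function $(R,g)\mapsto\tilde\rho_R(g)$ with
\begin{equation}\label{eq:proxy}
\tilde\rho_R\approx1+\rho_R\quad\text{on }\square,\qquad\int_\square\tilde\rho_R^{1/2}\approx I(R).
\end{equation}
Here we have used that $I(R)\ge I(2)>0$. A second application gives a semialgebraic function $\tilde I(R)\approx I(R)$. So the limit exists and is a nonnegative rational number.

The construction of $\tilde I$ is effective, and the structure constants can be carried along as parameters. This gives the finiteness statement. It also gives an algorithm, since for each rational $\kappa$ the assertion that $\tilde I(R)/R^\kappa$ has a finite positive limit is first-order.

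A change of inner products alters $|x|$, $|\eta|$ and $|J_\eta x|$, hence also $N_\eta$, by bounded factors, and so it does not affect $D$. Finally, any two stratifications of $\mathfrak g$ are conjugate under an automorphism.
\end{proof}

The next lemma is a variant of the polynomial Wolff axioms. Its proof is the Jacobian argument of \cite{KR}; see also \cite[\S2]{Zahl}.

\begin{lem}\label{lem:density}
Let $Y$ range over a semialgebraic family of subsets of $\R^d$, and let $0<\vartheta<1$. The union of all convex bodies $K$ with $|Y\cap K|\ge\vartheta|K|$ has outer measure $\lesssim\vartheta^{-d}|Y|$.
\end{lem}
\begin{proof}
Let $g$ belong to such a body. Polar coordinates centred at $g$ show that $Y$ occupies a proportion at least $\vartheta/d$ of some segment issuing from $g$. As $Y$ meets this segment in boundedly many intervals, $g$ belongs to
\[
Y^*=\{g\tc\text{there is $w$ with $g+tw\in Y$ for all $t\in(1-c\vartheta,1)$}\},
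\]
where $c>0$ depends only on the family. Choose $w=w(g)$ semialgebraically in $g\in Y^*$, in $\vartheta$ and in the parameters of the family. For $t\in(1-c\vartheta,1)$, the map $g\mapsto g+tw(g)$ sends $Y^*$ into $Y$, and each of its fibres has boundedly many isolated points. By the area formula,
\[
\int_{Y^*}|\det(1+tw'(g))|\,dg\lesssim|Y|.
\]
The determinant is a polynomial in $t$ of degree at most $d$, equal to $1$ at $t=0$. The mean of its modulus over $(1-c\vartheta,1)$ is therefore $\gtrsim\vartheta^d$, and so $\vartheta^d|Y^*|\lesssim|Y|$.
\end{proof}

\section{Decompositions of the dual of the second layer}\label{s:decomp}

We now obtain the two descriptions of $D$ that are needed for the upper and the lower bound. Let $Z_R=\{m\in\Z^{d_2}\tc|m|\le R\}$ and, for $M\subseteq Z_R$, set
\[
U(M)=M+[-1,1]^{d_2},\qquad U^*(M)=\bigcup_{1/4\le t\le1}tU(M).
\]

\begin{prp}\label{prp:partition}
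For $R\ge2$, the set $Z_R$ can be partitioned into $O(\log R)$ subsets $M$, each satisfying $|U^*(M)|\,|\CC(M)|\lesssim_\epsilon R^{D-d+\epsilon}$ for all $\epsilon>0$.
\end{prp}
\begin{proof}
Let $R'=R+\sqrt{d_2}$. For $|\eta|\le R'$, let $\tau(\eta)$ be the largest integer power $\tau$ of $2$ such that $\tilde\rho_{R'}\ge\tau$ on at least half of $\CC_\eta$. This function takes $O(\log R)$ values. By Lemma~\ref{lem:density} and \eqref{eq:proxy},
\[
|\CC(\{\eta\tc\tau(\eta)\ge\tau\})|\lesssim|\{\tilde\rho_{R'}\ge\tau\}|\lessapprox\tau^{-1/2}I(R').
\]
If instead $\tau(\eta)\le\tau$, then $\tilde\rho_{R'}<2\tau$ on half of $\CC_\eta$. Hence
\[
|\{\eta\tc\tau(\eta)\le\tau\}|\le2\int_{\{\tilde\rho_{R'}<2\tau\}}\rho_{R'}\lessapprox\tau^{1/2}I(R').
\]
Let $M_\tau$ be the set of those $m\in Z_R$ for which the maximum of $\tau(\cdot)$ on $U^*(\{m\})$ equals $\tau$. By \eqref{eq:slow}, $N_\eta$ is comparable to $N_m$ for $\eta\in U^*(\{m\})$, so the first estimate bounds $|\CC(M_\tau)|$. The second bounds $|U^*(M_\tau)|$, and the product is $\lessapprox I(R')^2$.
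\end{proof}

\begin{prp}\label{prp:selection}
Let $\epsilon>0$ and $0<\vartheta<1$, and let $R$ be large. There exist $\tau\ge1$, $M\subseteq Z_R$ and $Y\subseteq G$ such that, if $Y^+$ is the Euclidean $1/R$-neighbourhood of $Y$,
\begin{itemize}
\item[(i)] $\sum_{m\in M}\ind_{\CC_m}/|\CC_m|\le\tau$ outside $Y$;
\item[(ii)] $|Y^+\cap\CC_m|\le\vartheta|\CC_m|$ for all $m\in M$;
\item[(iii)] $\#M\gtrsim_\epsilon\vartheta^d\,\tau^{1/2}R^{(D-d)/2-3\epsilon}$.
\end{itemize}
\end{prp}
\begin{proof}
Set $\kappa=(D-d)/2$ and $\rho^*=\sum_{m\in Z_R}\ind_{\CC_m}/|\CC_m|$. By \eqref{eq:slow}, there is $c>0$ such that
\[
\rho_{R/2}(g/c)\lesssim\rho^*(g),\qquad\rho^*(g')\lesssim\rho_{2R}(cg)\quad\text{if }|g-g'|\le1/R.
\]
The nonzero values of $\rho^*$ lie between a positive constant and a power of $R$. So the first inequality yields $\tau_0\gtrsim1$ such that $Y_0=\{\rho^*\ge\tau_0\}$ has measure $\gtrsim_\epsilon\tau_0^{-1/2}R^{\kappa-\epsilon}$.

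Let $\tau^{1/2}=C_\epsilon\vartheta^{-d}R^{2\epsilon}\tau_0^{1/2}$, with $C_\epsilon$ large, and $Y=\{\rho^*>\tau\}$. Let $M$ consist of all $m\in Z_R$ satisfying (ii). Then (i) is clear. By the second inequality and \eqref{eq:proxy}, $cY^+$ is contained in a superlevel set of $\tilde\rho_{2R}$ of measure $\lessapprox\tau^{-1/2}I(2R)$. These superlevel sets form a semialgebraic family, so Lemma~\ref{lem:density} gives
\[
|\CC(Z_R\setminus M)|\lesssim_\epsilon\vartheta^{-d}\tau^{-1/2}R^{\kappa+\epsilon},
\]
and the left-hand side is at most $|Y_0|/2$ if $C_\epsilon$ is large. On the rest of $Y_0$, only elements of $M$ contribute to $\rho^*$. Integrating, we find $\#M\ge\tau_0|Y_0|/2$, which implies (iii).
\end{proof}

\section{Localization of kernels and the $L^1$-estimate}\label{s:upper}

For $a$ in the operator-valued Schwartz class $\mathcal S(G;\mathcal B(\HH))$, consider the left-invariant operator
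\begin{equation}\label{eq:A}
Af(g)=\int_Ga(g')\,f(gg'^{-1})\,dg'.
\end{equation}
Following Dixmier \cite{Dixmier} and Hulanicki \cite{Hulanicki}, we shall write functions of $H$ as superpositions of the operators $e^{itA}$, with $A=e^{-H}$. If $H$ is a positive Rockland operator, then $e^{-H}$ has the form \eqref{eq:A} with $\HH=\C$, and so does every Schwartz function of $H$ \cite{FS,Hulanicki}. We denote by $h_t$ the heat kernel of $L$.

\begin{lem}\label{lem:heat}
If $H$ is a system \eqref{eq:system}, then $e^{-H}$ has the form \eqref{eq:A}, and the Schwartz seminorms of $a$ are bounded in terms of $\max_j\|B_j\|$.
\end{lem}
\begin{proof}
Expand $e^{-H}$ in its Dyson series around $e^{-L}$. The $n$-th term is an integral over $\{t_0+\dots+t_n=1\}$ of $(d_1+1)^n$ summands. Each is a product of $n$ coefficients $B_j$ times a convolution of $n+1$ scalar functions of the form $h_{t_i}$ or $P_jh_{t_i}$. In $L^1$ with any of the submultiplicative weights $(1+|\cdot|_G)^\alpha$, these functions have norm $\lesssim t_i^{-1/2}$.

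A left-invariant differential operator applied to $f*k$ gives a finite sum of terms $(Xf)*(pk)$, with $X$ a left-invariant differential operator and $p$ a polynomial. We may therefore let all derivatives fall on a factor with $t_i\ge1/(n+1)$. It follows that any fixed left-invariant derivative of the $n$-th term has weighted $L^1$-norm at most $C^{n+1}/\Gamma((n+1)/2)$. These bounds are summable, and the norms in question define the Schwartz topology.
\end{proof}

Let $\vecU=-i\nabla_u$, and let $f^\mu(x)=\int f(x,u)e^{-i\mu(u)}\,du$. For $\phi$ in the Schwartz class, Plancherel's theorem gives
\begin{equation}\label{eq:bernstein}
\|\ind_E(\vecU)\phi\|_2\lesssim|E|^{1/2}.
\end{equation}
Fix a smooth $\psi\ge0$, supported in $[-1,1]^{d_2}$, whose integer translates add up to $1$. For a given $T\ge1$, set $\Pi_m=\psi(T\vecU-m)$ and $\Pi_M=\sum_{m\in M}\Pi_m$. The next estimate is the main analytic step. The comparison of left and right derivatives in its proof goes back to \cite{Hebisch,HZ}; see also \cite[\S3]{MartiniJoint}.

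\begin{prp}\label{prp:localization}
Let $A$ be self-adjoint of the form \eqref{eq:A}, let $\phi\in\mathcal S(G;\HH)$, and suppose that $|t|,|m|\le C_0T$. Then, for all $n\in\N$,
\[
\|(N_m\circ\delta_{1/T})^n\,\Pi_mAe^{itA}\phi\|_2\lesssim1.
\]
The constant depends only on $G$, $n$, $C_0$ and finitely many seminorms of $a$ and $\phi$.
\end{prp}
\begin{proof}
Let $k_t=\Pi_mAe^{itA}\phi$. Since $A$ is bounded on $L^2$ with any weight $(1+|\cdot|_G)^\alpha$, all the norms below are finite. Suppose that two weights of polynomial growth satisfy
\begin{equation}\label{eq:weights}
|w(gg')-w(g)|\lesssim T^{-1}(1+|g'|)^C\,\tilde w(g).
\end{equation}
As $\partial_tk_t=iAk_t$ and $A$ is self-adjoint, we then have
\begin{equation}\label{eq:gronwall}
\bigl|\partial_t\|wk_t\|_2\bigr|\le\|[w,A]k_t\|_2\lesssim T^{-1}\|\tilde wk_t\|_2.
\end{equation}
Taking $w=\tilde w=(1+|x|/T)^n$ and using Gronwall's lemma, we see that $(|x|/T)^nk_t$ is bounded in $L^2$.

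Let $\tilde X_j$ be the right-invariant field corresponding to $X_j$. On the partial Fourier transform $f^\mu$, the difference $X_j-\tilde X_j$ acts as multiplication by $i\langle J_\mu x,X_j\rangle$. If $X$ and $\tilde X$ are left- and right-invariant differential operators, then
\[
X\tilde Xk_t=\Pi_m(XA)e^{itA}\tilde X\phi
\]
is bounded in $L^2$. Hence $|J_\mu x|^nk_t^\mu(x)$ is bounded in $L^2(dx\,d\mu)$. On its support, $|J_mx|/T\lesssim|J_\mu x|+|x|/T$. Thus, with $y(x,u)=1+|S_mx|/T$,
\begin{equation}\label{eq:firstlayer}
\|y^nk_t\|_2\lesssim1.
\end{equation}

We turn to the second layer. Use the coordinates $x_j$ given by the eigenbasis $\{e_j\}_j$ of $S_m$. Take $\nu$ with $\|\nu\|_m=1$, and set $\nu_{jk}=\nu([e_j,e_k])$. By \eqref{eq:dualnorm}, $|\nu_{jk}|\le\beta_k\lesssim T$ for $j<k$, and in particular $|\nu|\lesssim T$. The polynomial
\[
p(x,u)=T^{-2}\Bigl(\nu(u)-\frac12\sum_{j<k}\nu_{jk}x_jx_k\Bigr)
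\]
satisfies, by the group law,
\[
p(gg')-p(g)=p(g')-T^{-2}\sum_{j<k}\nu_{jk}x_kx_j'.
\]
In each term of the sum, $g$ enters only through the coordinate with the larger eigenvalue. Therefore $|p(gg')-p(g)|\lesssim T^{-1}(1+|g'|)^2y(g)$, and \eqref{eq:weights} holds with $w=(1+|p|)^n$ and $\tilde w=w+y^n$. Moreover $\|wk_0\|_2\lesssim1$, because $|p|\lesssim(|u|+|x|^2)/T$ and $\Pi_m$ is a convolution in $u$ with a function of modulus $T^{-d_2}|\check\psi(\cdot/T)|$. So \eqref{eq:gronwall} and \eqref{eq:firstlayer} give $\|wk_t\|_2\lesssim1$.

Finally $T^{-2}|\nu(u)|\lesssim|p|+y^2$. Letting $\nu$ run through an orthonormal basis for $\|\cdot\|_m$ completes the proof.
\end{proof}

From now on $\Lambda=T^\epsilon$ for a small fixed $\epsilon>0$, and
\[
\Gamma_m=\delta_T(\Lambda\CC_m).
\]
A quantity is called \emph{negligible} if it is $O(T^{-n})$ for every $n$. Outside $\Gamma_m$ we have $N_m(\delta_{1/T}g)>\Lambda$ and $N_m(\delta_{1/T}g)\gtrsim|\delta_{1/T}g|$. So Fourier inversion and the Cauchy--Schwarz inequality give the following.

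\begin{cor}\label{cor:tails}
Let $A,\phi,m$ be as above, and let $\Theta:\R\to\C$ have Fourier transform supported in $[-C_0T,C_0T]$, with $\|\hat\Theta\|_1\lesssim T$. Then, for every $\alpha\ge0$, the function $(1+|\cdot|_G)^\alpha\,\Pi_mA\Theta(A)\phi$ has negligible $L^1$- and $L^2$-norms on $G\setminus\Gamma_m$.
\end{cor}

\begin{proof}[Proof of Proposition~\ref{prp:upper}]
Normalize $\|F\|_{W_q^s}=1$. Let $A=e^{-H}$ and write $F(\lambda)=e^{-\lambda}\Theta(e^{-\lambda})$, with $\Theta$ compactly supported in $(0,\infty)$. Let $\Theta=\sum_T\Theta_T$ be the Littlewood--Paley decomposition, where $T=1,2,4,\dots$, so that $\|\Theta_T\|_q\lesssim T^{-s}$ and $\|\hat\Theta_T\|_1\lesssim T$. Then $F=\sum_TF_T$, with
\[
F_T(\lambda)=\chi_0(\lambda)\,e^{-\lambda}\,\Theta_T(e^{-\lambda}).
\]
Here $\chi_0\equiv1$ for systems, while for Rockland operators $\chi_0\in C_c^\infty((0,\infty))$ equals $1$ on $[1/2,2]$. In both cases $\chi_0(H)\phi$ is a Schwartz function, so Corollary~\ref{cor:tails} applies to $F_T(H)\phi$.

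We claim that
\begin{equation}\label{eq:mass}
\|\Pi_MF_T(H)\phi\|_2^2\lesssim T^{-2s-d_2}|U^*(M)|.
\end{equation}
For systems this follows from the spectral theorem and \eqref{eq:bernstein}. For a Rockland operator of degree $\ell$ we average over dilations, as in \cite[Lemma~2.2]{Yang}. Let $E=T^{-1}U(M)$ and $E^*=T^{-1}U^*(M)$. Let $\varrho$ be the spectral measure of $H$ for the vector $\ind_{E^*}(\vecU)a$, whose mass is $\lesssim|E^*|$. By homogeneity, the convolution kernels satisfy
\[
\|\ind_E(\vecU)\Kern_{F_T(H)}\|_2^2\le t^Q\|\ind_{E^*}(\vecU)\Kern_{F_T(t^\ell H)}\|_2^2=t^Q\int|F_T(t^\ell\lambda)|^2e^{2\lambda}\,d\varrho(\lambda)
\]
for $1\le t\le2$. Integration in $t$ bounds the left-hand side by $C\|F_T\|_2^2|E^*|$, and \eqref{eq:mass} follows by Young's inequality.

Since $|\vecU|^2A$ is bounded, $A$ has small norm on functions of large central frequency. As $\Theta$ vanishes near $0$, we get $F(H)=\psi_0(\vecU)F(H)$ for some $\psi_0\in C_c^\infty(\snd^*)$. The operator $\psi_0(\vecU)$ is bounded on weighted $L^1$, so it suffices to estimate $\Pi_{Z_R}F_T(H)\phi$ with $R=CT$.

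Let $M$ be one of the sets in Proposition~\ref{prp:partition}. The union of the $\Gamma_m$, $m\in M$, has measure $\Lambda^dT^Q|\CC(M)|$, and $|g|_G\lesssim\Lambda T$ there. We use the Cauchy--Schwarz inequality and \eqref{eq:mass} on this union, and Corollary~\ref{cor:tails} outside it. Up to a negligible error,
\[
\|(1+|\cdot|_G)^\alpha\Pi_MF_T(H)\phi\|_1\lesssim\Lambda^{\alpha+d/2}\,T^{\alpha-s+(Q-d_2)/2}\bigl(|U^*(M)|\,|\CC(M)|\bigr)^{1/2}.
\]
Since $Q-d_2=d$, this is $\lesssim T^{\alpha-s+D/2+C\epsilon}$. For $\epsilon$ small we can sum over $M$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
We may assume that $\sum_{j\in\Z}\chi(2^{-j}\cdot)=1$ on $(0,\infty)$. Let $F_j=F(2^j\cdot)\chi$. A dilation conjugates $2^{-j}H$ to an operator $H_j$, which is $H$ itself in case (i), and $L+2^{-j/2}\sum_kB_kP_k+2^{-j}B_0$ in case (ii). In the latter case the relevant $j$ are bounded from below, so the coefficients stay bounded.

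If $\Kern_j$ and $a_j$ are the kernels of $F_j(H_j)$ and $e^{-H_j}$, then $\Kern_jv=e^{H_j}F_j(H_j)(a_jv)$ for $v\in\HH$. Proposition~\ref{prp:upper}, with $\phi=a_jv$ and $\phi=\tilde X_ka_jv$, gives
\[
\|(1+|\cdot|_G)^\alpha\Kern_jv\|_1+\sum_k\|\tilde X_k\Kern_jv\|_1\lesssim|v|
\]
for some $\alpha>0$. Rescaling and summing, we find that the kernel $\Kern$ of any partial sum of $\sum_jF_j(2^{-j}H)$ satisfies
\[
\int_{|g|_G>2|g'|_G}|\Kern(g'^{-1}g)v-\Kern(g)v|\,dg\lesssim|v|.
\]
This form of H\"ormander's condition is all that the Calder\'on--Zygmund proof of the weak type $(1,1)$ requires. Interpolation and duality give the $L^p$-bounds.
\end{proof}

\section{A driven Schr\"odinger equation}\label{s:driven}

In this section and the next, $1/\epsilon$ is a large integer, $T$ is large, and
\[
\Lambda=T^\epsilon,\qquad R=T\Lambda^{-2}.
\]
Implicit constants may depend on $\epsilon$, but the exponent $C$ in $\Lambda^C$ depends only on $G$.

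Let $\tau,M,Y$ be given by Proposition~\ref{prp:selection}, for a value of $\vartheta$ to be fixed later; none of the estimates below depends on it. The conclusions of that proposition survive if $M$ is replaced by a subset of comparable cardinality. We do so twice.

First, let $K_\eta=-2iJ_\eta$. This is a Hermitian operator on $\fst\otimes\C$, with symmetric spectrum. For $m\in M$, let $\mathcal F$ be the set of those $\Omega\in\{\Lambda,\Lambda^2,\dots,T/\Lambda\}$ for which $K_m$ has no eigenvalue in $[\Omega/4,4\Omega]$. We may assume that $\mathcal F$ is the same for all $m\in M$. Then
\begin{equation}\label{eq:nonresonance}
|b\pm\Omega|\gtrsim|b|+\Omega\qquad\text{for }\Omega\in\mathcal F,\ b\in\operatorname{spec}K_\eta,\ \eta\in U(M).
\end{equation}
At most $d_1$ powers of $\Lambda$ are missing from $\mathcal F$, and $T/\Lambda=\Lambda R$ is not one of them. So
\begin{equation}\label{eq:dense}
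\text{for $0\le b\lesssim R$ there is $\Omega\in\mathcal F$ with }2b\le\Omega\lesssim\Lambda^{d_1+1}(1+b).
\end{equation}

Second, we choose a time at which the waves do not focus. Let $c_1=1/(10d_1)$, and let $c_0\in(0,1/2)$ be so small that $8c_0\|J_\nu\|\le c_1$ for $\nu\in[-1,1]^{d_2}$. For any $b\ge0$, the proportion of $t_0\in[c_0T,2c_0T]$ for which $t_0b/T$ lies within $c_1$ of $\{\pi,2\pi,\dots\}$ is at most $5c_1$. We can therefore fix $t_0$, and discard at most half of $M$, so that this happens for no singular value $b$ of any $J_m$, $m\in M$. Then $|\sin(tb/T)|\gtrsim\min\{1,b\}$ whenever $|t-t_0|\le\Lambda$ and $b$ is a singular value of $J_\eta$, $\eta\in U(M)$.

By Mehler's formula (see \cite[Proposition~4]{MMtop} or \cite[Lemma~2.1]{Yang}), for $\Re z>0$ we have $|h_z^\mu(x)|^2\lesssim\prod_jb_j/|\sinh(zb_j)|$, where $b_1,\dots,b_{d_1}$ are the singular values of $J_\mu$. Consequently
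\begin{equation}\label{eq:mehler}
|h_{1+it}^{\eta/T}(x)|^2\lesssim T^{-d_1}/|\CC_\eta^1|\qquad\text{for }\eta\in U(M),\ |t-t_0|\le\Lambda.
\end{equation}

We now define the force. Fix a finite set $\mathcal V\subseteq\fst\otimes\C$ such that a Hermitian operator $B$ is determined by the numbers $\langle Bv,v\rangle$, $v\in\mathcal V$, and let $\mathcal A=\mathcal F\times\mathcal V$. Take a nonzero real $\varphi\in C_c^\infty(\R)$, depending only on $\epsilon$, with translates $\varphi_\alpha$, $\alpha\in\mathcal A$, supported in disjoint subintervals of $(c_0/4,c_0/2)$. For $\omega\in[1,2]^{\mathcal A}$, let
\[
f(t)=f_\omega(t)=\Lambda^{-1}\sum_{\alpha=(\Omega,v)\in\mathcal A}\sqrt{\omega_\alpha}\,\varphi_\alpha(t/T)\,\Re(e^{i\Omega t/T}v)\in\fst.
\]
For $\mu=\eta/T$, define $z(t),y(t)\in\fst$ and $\theta(t)\in\R$, vanishing for $t\le0$, by
\begin{equation}\label{eq:ode}
y=J_\mu z,\qquad\dot z=2y+f,\qquad\dot\theta=-\langle y,f\rangle/2.
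\end{equation}
Finally let $\varphi^\star(t)=\int\varphi(t')\varphi(t'+t)\,dt'$, and define $\Phi:\snd^*\to\R^{\mathcal A}$ by
\[
\Phi_{(\Omega,v)}(\eta)=\langle\gamma_\Omega(K_\eta)v,v\rangle,\qquad\gamma_\Omega(b)=\frac b8\int_0^\infty\varphi^\star(t)\sin(t(\Omega-b))\,dt.
\]

\begin{lem}\label{lem:pulses}
Let $\eta\in U(M)$.
\begin{itemize}
\item[(i)] $|f^{(n)}|+|y^{(n)}|\lesssim_n\Lambda^{-1-n}$ for all $n\in\N$.
\item[(ii)] For $t\ge c_0T/2$, both $z(t)$ and $\theta(t)+T\Lambda^{-2}\,\omega\cdot\Phi(\eta)$ are negligible.
\end{itemize}
\end{lem}
\begin{proof}
With $K=K_\eta$, we have
\[
z(Tt)=T\int_0^te^{i(t-t')K}f(Tt')\,dt',\qquad y=\frac{i}{2T}Kz.
\]
By \eqref{eq:nonresonance}, one integration by parts gives $|y|\lesssim\Lambda^{-1}$. The rest of (i) follows from $\Omega\le T/\Lambda$, $\dot y=J_\mu(2y+f)$ and $\|J_\mu\|\lesssim\Lambda^{-2}$.

Once a pulse is over, we can integrate by parts repeatedly without boundary terms. Since $\Omega\ge\Lambda$, its contribution to $z$ and $y$ is negligible from then on. This proves the claim on $z$. It also shows that the interactions between different pulses contribute negligibly to the final phase
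\[
\theta(\infty)=-\frac T4\int_0^\infty\!\!\int_\R\langle iKe^{itK}f(Tt'),f(T(t'+t))\rangle\,dt'\,dt.
\]
For a single pulse we use the identity $2\langle B\Re a,\Re a'\rangle=\Re\langle Ba,a'\rangle+\Re\langle Ba,\overline{a'}\rangle$, valid for the real operator $B=iKe^{itK}$. The second term carries the factor $e^{2i\Omega t'}$, so its integral in $t'$ is negligible. The first term contributes
\[
-\frac{T\omega_\alpha}{8\Lambda^2}\int_0^\infty\varphi^\star(t)\,\Re\langle iKe^{it(K-\Omega)}v,v\rangle\,dt=-T\Lambda^{-2}\omega_\alpha\Phi_\alpha(\eta).\qedhere
\]
\end{proof}

The phases $\Phi$ separate central frequencies at the scale dual to $\CC^2_\eta$.

\begin{lem}\label{lem:separation}
For all $\eta\in U(M)$,
\[
\int_{U(M)}(1+T|\Phi(\eta)-\Phi(\eta')|)^{-2d_2-2}\,d\eta'\lesssim\Lambda^CT^{-d_2}/|\CC^2_\eta|.
\]
\end{lem}
\begin{proof}
Let $\gamma(\lambda)=\int_0^\infty\varphi^\star(t)\sin(t\lambda)\,dt$. Integration by parts gives $\gamma(\lambda)=\|\varphi\|_2^2\lambda^{-1}+O(\lambda^{-2})$ and $\gamma'(\lambda)=-\|\varphi\|_2^2\lambda^{-2}+O(\lambda^{-3})$ as $\lambda\to\infty$. Hence, for $|b|\le\Omega/2$,
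\[
8\gamma_\Omega'(b)=\|\varphi\|_2^2\,\Omega(\Omega-b)^{-2}+O(\Omega^{-2})\gtrsim\Omega^{-1}.
\]
Let $\nu=\eta-\eta'$, and let $\{\xi_j\}_j$, $\{\xi_k'\}_k$ be orthonormal eigenbases of $K_\eta$, $K_{\eta'}$, with eigenvalues $b_j$, $b_k'$. Then $\langle K_\nu\xi_j,\xi_k'\rangle=(b_j-b_k')\langle\xi_j,\xi_k'\rangle$, whereas
\[
\langle(\gamma_\Omega(K_\eta)-\gamma_\Omega(K_{\eta'}))\xi_j,\xi_k'\rangle=(\gamma_\Omega(b_j)-\gamma_\Omega(b_k'))\langle\xi_j,\xi_k'\rangle.
\]
For each pair $j,k$, choose $\Omega$ by \eqref{eq:dense} with $b=\max\{|b_j|,|b_k'|\}$. By the choice of $\mathcal V$, we obtain
\[
\Delta:=\Bigl(\sum_{j,k}\frac{|\langle K_\nu\xi_j,\xi_k'\rangle|^2}{1+b_j^2+b_k'^2}\Bigr)^{1/2}\lesssim\Lambda^{d_1+1}|\Phi(\eta)-\Phi(\eta')|.
\]
Now $\Delta$ is comparable to the norm of the functional $\nu([\cdot,\cdot])$ on $\fst\otimes\fst$ with respect to the form $S_\eta^2\otimes1+1\otimes S_{\eta'}^2$. This form is $\lesssim T^2$, and $S_{\eta'}^2\lesssim(1+|\nu|)^2S_\eta^2$. So $|\nu|\lesssim T\Delta$ and $\|\nu\|_\eta\lesssim(1+|\nu|)\Delta$, whence
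\[
1+T\|\nu\|_\eta\lesssim(1+T\Delta)^2\lesssim\Lambda^C(1+T|\Phi(\eta)-\Phi(\eta')|)^2.
\]
The integral of $(1+T\|\nu\|_\eta)^{-d_2-1}$ over $\snd^*$ is a constant times $T^{-d_2}/|\CC_\eta^2|$, and the lemma follows.
\end{proof}

We make the equation autonomous by treating time as a coordinate, as in \cite{Howland}. Fix a smooth probability density $\varpi$ supported in $[1,2]^{\mathcal A}$, and let
\[
\HH=L^2(\R\times[1,2]^{\mathcal A},d\sigma\,\varpi(\omega)\,d\omega),\qquad\clk=-i\partial_\sigma.
\]
With $P=(P_1,\dots,P_{d_1})$, define
\[
H=H_T=L+f_\omega(\sigma)\cdot P+\clk\,\ind_{\{|\clk|\le\Lambda^{-1/2}\}}.
\]
This is a system \eqref{eq:system}, with coefficients of norm $\lesssim\Lambda^{-1/2}$. Let $w(\sigma)=T^{-1/2}w_0(\sigma/T)$, where $w_0\in C_c^\infty((0,c_0/4))$ and $\|w_0\|_2=1$, and set
\[
\phi=h_1\otimes w,\qquad\mathcal E=\exp\bigl(-iT\Lambda^{-2}\,\omega\cdot\Phi(T\vecU)\bigr).
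\]
The next lemma expresses the familiar fact that an oscillator driven around a closed loop only acquires a phase (cf.\ \cite{SM}).

\begin{lem}\label{lem:model}
For $m\in M$ and $|t-t_0|\le\Lambda$, the difference $e^{-itH}\Pi_m\phi-\mathcal Ee^{-it(L+\clk)}\Pi_m\phi$ is negligible in $L^2$.
\end{lem}
\begin{proof}
At central frequency $\mu$ we have $P=-i\nabla_x+J_\mu x/2$, so $i[a\cdot P,a'\cdot P]=\langle J_\mu a,a'\rangle$. Let $W$ be the unitary operator which, for fixed $\mu,\sigma,\omega$, acts on $L^2(\fst)$ as $e^{i\theta(\sigma)}e^{-iz(\sigma)\cdot P}$. By \eqref{eq:ode}, $W^{-1}PW=P+y$ and
\begin{equation}\label{eq:conj}
W^{-1}\clk W=\clk+\dot\theta-\dot z\cdot(P+y/2)=\clk-(2y+f)\cdot P-\langle y,y+f\rangle.
\end{equation}
Hence $H_0=L+f\cdot P+\clk$ satisfies $W^{-1}H_0W=L+\clk$. Therefore
\[
\Psi_t=We^{-it(L+\clk)}\Pi_m\phi=W\bigl(\Pi_mh_{1+it}\otimes w(\cdot-t)\bigr)
\]
solves $i\partial_t\Psi_t=H_0\Psi_t$. Moreover $\Psi_0=\Pi_m\phi$, because $W=1$ for $\sigma\le c_0T/4$.

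All left-invariant derivatives of $h_{1+it}$ are bounded in $L^2$ uniformly in $t$, since $e^{itL}Pe^{-itL}=e^{2tJ_\mu}P$. From \eqref{eq:conj} and Lemma~\ref{lem:pulses}(i) we thus get $\|\clk^n\Psi_t\|_2\lesssim_n\Lambda^{-n}$ for all $t$. It follows that
\[
\|(H-H_0)\Psi_t\|_2\le\Lambda^{(n-1)/2}\|\clk^n\Psi_t\|_2
\]
is negligible. By Duhamel's formula, so is $\|e^{-itH}\Pi_m\phi-\Psi_t\|_2$ for $|t|\le T$. If $|t-t_0|\le\Lambda$, then $w(\cdot-t)$ is supported in $\{\sigma\ge c_0T/2\}$, where Lemma~\ref{lem:pulses}(ii) allows us to replace $W$ by $\mathcal E$.
\end{proof}

\section{Sharpness of the order $D/2$}\label{s:lower}

Let $k=e^{-it_0H}\chi(H)\phi$. For $m\in M$ set
\[
k_m=\frac1{2\pi}\int_{|t-t_0|\le\Lambda}\hat\chi(t_0-t)\,\mathcal Ee^{-it(L+\clk)}\Pi_m\phi\,dt,
\]
and let $\tilde k=\sum_{m\in M}\ind_{\Gamma_m}k_m$.

\begin{lem}\label{lem:wave}
\begin{itemize}
\item[(i)] $\|\tilde k-\Pi_Mk\|_2$ is negligible.
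\item[(ii)] $\langle k,\Pi_Mk\rangle\gtrsim T^{-d_2}\,\#M$.
\item[(iii)] $|\tilde k|^2\lesssim\Lambda^CT^{-Q-d_2}\sum_{m\in M}\ind_{\Gamma_m}/|\CC_m|$ pointwise on $G$.
\end{itemize}
\end{lem}
\begin{proof}
By Fourier inversion and Lemma~\ref{lem:model}, $\|\Pi_mk-k_m\|_2$ is negligible. Moreover $k=A\Theta(A)\phi$, where $A=e^{-H}$ and $\Theta(\lambda)=\lambda^{it_0-1}\chi(-\log\lambda)$. The function $\hat\Theta(t)$ is bounded, and is $O(|t|^{-n})$ for $|t|\ge C_0T$ and every $n$, uniformly in $T$. By Lemma~\ref{lem:heat} and Corollary~\ref{cor:tails}, $\Pi_mk$ is negligible in $L^2(G\setminus\Gamma_m)$. This proves (i).

Up to a negligible error, $\|\Pi_mk\|_2=\|\chi(L+\clk)\Pi_m\phi\|_2$. Since $\|\clk w\|_2\lesssim T^{-1}$, this equals $\|\Pi_m\chi(L)h_1\|_2+O(T^{-1-d_2/2})$. Now $\chi(L)h_1$ is a Schwartz function, and $(\chi(L)h_1)^0\ne0$, because it is the corresponding kernel for the Euclidean Laplacian on $\fst$. As $|m|/T\le\Lambda^{-2}$, we get $\|\Pi_mk\|_2^2\gtrsim T^{-d_2}$. Part (ii) follows because $\Pi_m\ge\Pi_m^2$.

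For (iii), fix $g=(x,u)$ and let $M'=\{m\in M\tc g\in\Gamma_m\}$. By Minkowski's inequality it suffices to bound, for each $t$ with $|t-t_0|\le\Lambda$, the norm in $\HH$ of
\[
w(\sigma-t)\,T^{-d_2}\int e^{-iT\Lambda^{-2}\omega\cdot\Phi(\eta)}\,b(\eta)\,d\eta,
\]
where
\[
b(\eta)=\sum_{m\in M'}\psi(\eta-m)\,e^{i\eta(u)/T}\,h_{1+it}^{\eta/T}(x).
\]
Expanding the square and using $2|b(\eta)b(\eta')|\le|b(\eta)|^2+|b(\eta')|^2$, we bound the squared norm by
\[
T^{-2d_2}\int|b(\eta)|^2\int_{U(M)}\bigl|\hat\varpi\bigl(T\Lambda^{-2}(\Phi(\eta)-\Phi(\eta'))\bigr)\bigr|\,d\eta'\,d\eta.
\]
By Lemma~\ref{lem:separation}, \eqref{eq:mehler} and \eqref{eq:slow}, this is $\lesssim\Lambda^CT^{-d_1-3d_2}\sum_{m\in M'}|\CC_m|^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:lower}]
We test $k$ against $\tilde k$, after removing the region where too many of the $\Gamma_m$ overlap. Let $Y'$ be the $1/(2R)$-neighbourhood of $Y$. Let $\zeta_0\ge0$ be a Schwartz function on $\snd$, with integral $1$ and Fourier transform supported in the unit ball. Define $\zeta$ as the convolution, in the variable $u$, of the characteristic function of $\delta_T(\Lambda Y')$ with $T^{-d_2}\zeta_0(\cdot/T)$. Then $0\le\zeta\le1$. Since $\Lambda T^2/R=\Lambda^3T$, the function $1-\zeta$ is negligible on $\delta_T(\Lambda Y)$, and $\zeta$ is negligible outside $\delta_T(\Lambda Y^+)$.

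Set $k^*=(1-\zeta)\tilde k$. By Lemma~\ref{lem:wave} and Proposition~\ref{prp:selection}(i),(ii), we have, up to negligible errors,
\[
\|k^*\|_\infty^2\lesssim\Lambda^CT^{-Q-d_2}\tau,\qquad\|\zeta\,\Pi_Mk\|_2^2\lesssim\Lambda^{C_1}\vartheta\,T^{-d_2}\,\#M,
\]
where $C_1$ depends only on $G$. We now fix $\vartheta=\Lambda^{-C_1-1}$.

The central frequencies of $\zeta\,\Pi_Mk$ lie in a set $E$ of measure $\lesssim T^{-d_2}\#M$. By \eqref{eq:bernstein}, $\|\ind_E(\vecU)k\|_2\lesssim|E|^{1/2}$, and so
\[
|\langle k,\zeta\,\Pi_Mk\rangle|\lesssim\Lambda^{-1/2}\,T^{-d_2}\,\#M.
\]
Together with Lemma~\ref{lem:wave}(i),(ii), this gives $|\langle k,k^*\rangle|\gtrsim T^{-d_2}\#M$. The support of $k^*$ has measure $\lesssim\Lambda^dT^Q$. By H\"older's inequality and Proposition~\ref{prp:selection}(iii),
\[
\|k\|_p\gtrsim\Lambda^{-C}\,T^{d/2-Q(1-1/p)}\,\tau^{-1/2}\,\#M\gtrsim\Lambda^{-C}\,T^{D/2-Q(1-1/p)}.
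\]
Since $\|\phi\|_p\lesssim1$ and $\epsilon$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Apply Proposition~\ref{prp:lower} along a sequence $\epsilon_n\to0$, choosing $T_n\to\infty$ so large that $c_{\epsilon_n}\ge T_n^{-\epsilon_n}$, $H_{T_n}\ge-1/2$, and the coefficients have norm at most $1$. Then $H=\bigoplus_n(H_{T_n}+1)$ is a system \eqref{eq:system} with spectrum in $[1/2,\infty)$.

Let $0<s<D/2$, and take $p\in(1,2)$ with $s+Q(1-1/p)<D/2$. Suppose that $F(H)$ is $L^p$-bounded for all $F\in W_\infty^s$ supported in $[3/2,3]$. The closed graph theorem then gives $\|F(H)\|_{p\to p}\lesssim\|F\|_{W_\infty^s}$ for such $F$. But the functions $F(\lambda)=e^{-it_0(\lambda-1)}\chi(\lambda-1)$ have norm $\lesssim T_n^s$, and this contradicts Proposition~\ref{prp:lower}.
\end{proof}

If the $B_j$ are compressed to an exhausting sequence of finite-dimensional subspaces of $\HH$, the resulting matrix systems converge to $H$ in the strong resolvent sense. By Fatou's lemma, the estimate just disproved cannot hold uniformly for them either.

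\section{Groups with $D=d$ and free groups}\label{s:examples}

If the ball $\{|\eta|\le R\}$ is covered by sets $E_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cover}
I(R)\le\sum_i\bigl(|E_i|\,|\CC(E_i)|\bigr)^{1/2}.
\end{equation}
We combine this with the following estimate.

\begin{lem}\label{lem:volume}
$\int_{|\eta|\le R}|\CC_\eta^2|\,d\eta\lessapprox1$.
\end{lem}
\begin{proof}
Let $\Xi(\eta)=(\Omega(\Omega+J_\eta)^{-1})_\Omega$, where $\Omega$ runs through the powers of $2$ between $1$ and $CR$. Its $O(\log R)$ scalar components are rational functions of bounded degree, with modulus at most $1$. With $b_j^2=\beta_j^2-1$,
\[
|\Xi'(\eta)\nu|^2=\sum_\Omega\sum_{j,k}\frac{\Omega^2\,\nu([e_j,e_k])^2}{(\Omega^2+b_j^2)(\Omega^2+b_k^2)}\gtrsim\|\nu\|_\eta^2.
\]
So $|\CC_\eta^2|$ is dominated by the sum of the moduli of the $d_2\times d_2$ minors of $\Xi'(\eta)$. Each of these has bounded integral, by the area formula and B\'ezout's theorem.
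\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)--(v)]
We already know that $D\ge d$. On a direct product, $N_{(\eta,\eta')}(g,g')$ is comparable to $N_\eta(g)+N_{\eta'}(g')$. The integrals in \eqref{eq:D} then factor, up to constants, and (ii) follows.

Suppose that the rank is constant, and let $\eta\ne0$ and $x,x'\in\ker J_\eta$. For any $\nu$ there is a smooth curve $x(t)\in\ker J_{\eta+t\nu}$ with $x(0)=x$. Differentiating $\langle J_{\eta+t\nu}x(t),x'\rangle=0$ at $t=0$, we get $\nu([x,x'])=0$. Thus $\ker J_\eta$ is abelian. The nonzero singular values of $J_\eta$ are comparable to $|\eta|$, so $\CC_\eta^2$ lies in a ball of radius $C/(1+|\eta|)$. Applying \eqref{eq:cover} to the unit ball and the dyadic shells gives (iii).

For (iv) and (v), split $\{|\eta|\le R\}$ into $\lessapprox1$ sets $E$, on each of which $\beta_1,\dots,\beta_{d_1}$ and $|\CC^2_\eta|$ are constant up to a factor $2$. Suppose that $E$ is a union of $n(E)$ subsets, on each of which the form $S_\eta^2$ is constant up to bounded factors. Then Lemma~\ref{lem:volume} gives
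\begin{equation}\label{eq:count}
|E|\,|\CC(E)|\lessapprox n(E)\,(\beta_1\cdots\beta_{d_1})^{-1}.
\end{equation}
On $E$, the quantity $1+|\eta|$ is comparable to $\beta_{d_1}$. Covering $E$ by unit neighbourhoods of rays and using \eqref{eq:slow}, we may take $n(E)\lesssim\beta_{d_1}^{d_2-1}$. By compactness of the unit sphere, $\beta_1\cdots\beta_{d_1}\gtrsim\beta_{d_1}^r$. This proves (iv).

Alternatively, let $\beta$ be the diagonal matrix with entries $\beta_j$. On $E$, each form $S_\eta^2$ is comparable to an orthogonal conjugate of $\beta^2$. Let $\mathcal O$ be the set of orthogonal matrices $O$ with $\|\beta O^{\pm1}\beta^{-1}\|\le2$. It contains the exponentials of the skewsymmetric matrices whose $(j,k)$ entries are at most $c\beta_j/\beta_k$ in modulus for $j<k$. So its Haar measure is $\gtrsim\prod_{j<k}\beta_j/\beta_k$. A maximal family of disjoint left translates of $\mathcal O$ shows that we may take $n(E)\lesssim\prod_{j<k}\beta_k/\beta_j$. The right-hand side of \eqref{eq:count} is then dominated by
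\[
\prod_{i=1}^{d_1-1}(\beta_{i+1}/\beta_i)^{(i-1)(d_1-i)}.
\]
The product of the ratios $\beta_{i+1}/\beta_i$ is $\lesssim R$. The $i$-th ratio is $1$ unless $d_1-i$ is even, because the nonzero singular values of $J_\eta$ have even multiplicity. This proves the inequality in (v).

Finally let $G$ be free, and identify $\snd$ with the space of skewsymmetric matrices. Let $0<2k<d_1$ and $l=d_1-2k$. Let $E$ be the set of those $\eta$ for which $J_\eta$ has $2k$ singular values in $[cR,2cR]$ and the others in $[0,1]$, where $c$ is small. Let $V_\eta$ be the $l$-dimensional spectral subspace belonging to the latter. The matrices of rank $2k$ form a conic submanifold of codimension $\binom l2$. Hence $|E|$ is comparable to $R^{d_2-\binom l2}$, and $|\CC_\eta|$ is comparable to $R^{-2k}/|E|$ for $\eta\in E$.

Let $Y$ be the set of those $(x,u)$ for which the $l$-th largest singular value of the $d_1\times(d_1+1)$ matrix $(x\,|\,u)$ exceeds a small constant. It occupies a fixed proportion of each $\CC_\eta$, $\eta\in E$. If $(x,u)\in Y\cap\CC_\eta$, then the columns of this matrix lie within $O(1/R)$ of $V_\eta$, and they determine $V_\eta$ up to $O(1/R)$. By rotation invariance, this confines $\eta$ to a fraction $O(R^{-2kl})$ of $E$. So $\rho_E=\int_E\ind_{\CC_\eta}|\CC_\eta|^{-1}\,d\eta$ satisfies
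\[
\int_Y\rho_E\gtrsim|E|,\qquad\sup_Y\rho_E\lesssim R^{2k-2kl}|E|^2.
\]
Therefore $I(R)\gtrsim R^{k(l-1)}$, that is, $D\ge d+2k(d_1-1-2k)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.
\bibitem{Christ} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991), 73--81.
\bibitem{Dixmier} J. Dixmier, \emph{Op\'erateurs de rang fini dans les repr\'esentations unitaires}, Publ. Math. IH\'ES 6 (1960), 13--25.
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.
\bibitem{Hebisch} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993), 231--239.
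\bibitem{HZ} W. Hebisch and J. Zienkiewicz, \emph{Multiplier theorem on generalized Heisenberg groups II}, Colloq. Math. 69 (1995), 29--36.
\bibitem{Howland} J. S. Howland, \emph{Stationary scattering theory for time-dependent Hamiltonians}, Math. Ann. 207 (1974), 315--335.
\bibitem{Hulanicki} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.
\bibitem{KR} N. H. Katz and K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. 28 (2018), 1706--1716.
\bibitem{MartiniJoint} A. Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier 62 (2012), 1215--1263.
\bibitem{MartiniHR} A. Martini, \emph{Spectral multipliers on Heisenberg--Reiter and related groups}, Ann. Mat. Pura Appl. 194 (2015), 1135--1155.
\bibitem{MMN32} A. Martini and D. M\"uller, \emph{$L^p$ spectral multipliers on the free group $N_{3,2}$}, Studia Math. 217 (2013), 41--55.
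\bibitem{MMnew} A. Martini and D. M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. 109 (2014), 1229--1263; arXiv:1306.0387.
\bibitem{MMtop} A. Martini and D. M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016), 680--702.
\bibitem{MMwave} A. Martini and D. M\"uller, \emph{Sharp $L^p$-bounds for the wave equation on the free two-step Carnot group on three generators}, arXiv:2612.39557.
\bibitem{MMNG} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.
\bibitem{MauceriMeda} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana 6 (1990), 141--154.
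\bibitem{MuellerStein} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994), 413--440.
\bibitem{SM} A. S{\o}rensen and K. M{\o}lmer, \emph{Entanglement and quantum computation with ions in thermal motion}, Phys. Rev. A 62 (2000), 022311.
\bibitem{Yang} Z. Yang, \emph{Sharp spectral multiplier thresholds on two-step stratified Lie groups}, arXiv:2612.37612.
\bibitem{Zahl} J. Zahl, \emph{New Kakeya estimates using Gromov's algebraic lemma}, arXiv:1908.05314.
\end{thebibliography}

\end{document}
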